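# Decompositions of 4-manifolds with 1-LCC singular sets are shrinkable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let f : M → X be a proper cell-like map defined on a 4-manifold, and suppose that X is a 4-manifold outside a closed 1-LCC set Y of dimension at most 2. It is proved that f is a near homeomorphism. This is the 1-LCC shrinking theorem in dimension 4. It was known from [BDVW] when Y is a 1-dimensional ANR away from a closed 0-dimensional subset. It follows that a generalized 4-manifold is a manifold if and only if singular disks can be pushed off its singular set. The same method tames every 1-LCC compactum of dimension at most 1 in a 4-manifold. In outline: suitable embeddings of a neighborhood of f⁻¹(Y) are extended to ambient homeomorphisms. This yields an engulfing theorem, which allows small pieces of f⁻¹(Y) to be squeezed without stretching the other point inverses.

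## 1. Introduction.

A proper map f : M → X from a manifold onto a metric space is *cell-like* if each point inverse contracts in each of its neighborhoods. The basic problem of decomposition space theory is to decide when f is a *near homeomorphism*, that is, when it can be approximated by homeomorphisms. In dimensions at least 5, with X finite-dimensional, Edwards [E] showed that this happens exactly when X has the disjoint disks property. In dimension 4, where the theory had its best known application [F], no comparable criterion is available [HR].

The shrinking theorems used in dimension 4 mostly constrain the point inverses. Meier, Orson and Ray [MOR] shrink null decompositions into recursively starlike-equivalent sets of bounded filtration length. Ancel [A] removes the bound and treats all null decompositions into recursively squeezable sets.

The high-dimensional theory also rests on a result of a different kind, the *1-LCC shrinking theorem*. It permits arbitrary cell-like point inverses, in any number, and constrains only the position of the singular set in X. A closed set Y ⊂ X is *1-LCC* if each neighborhood U of each y ∈ Y contains a neighborhood V of y such that every loop in V − Y contracts in U − Y. In dimensions at least 5 the theorem is due to Cannon, Bryant and Lacher [CBL] in the trivial range, and to Edwards [E] in general.

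In dimension 4, Bestvina, Daverman, Venema and Walsh [BDVW] proved it when Y is 0-dimensional, and when Y is a 1-dimensional ANR away from a closed 0-dimensional subset. To my knowledge the general case has remained open. It includes, for example, the Menger curve and the product of a Cantor set with an interval. This article settles it.

**Main Theorem.** Let f : M → X be a proper cell-like map from a 4-manifold onto a metric space. Suppose Y is a closed 1-LCC subset of X, dim Y ≤ 2, and X − Y is a 4-manifold. Then X is a 4-manifold and f is a near homeomorphism.

The hypotheses force dim Y ≤ 1, and the statement is false for dim Y = 3.

The high-dimensional proof isotopes a 2-skeleton of M off f⁻¹(Y). In dimension 4 that is an unknotting problem with free fundamental groups, to which Freedman's theory does not apply. We avoid 2-skeleta. Instead we detach a small piece of f⁻¹(Y) from M, rebuild the manifold around it by surgery, and identify the result with M by an h-cobordism argument. Only local simple connectivity is needed.

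Several ingredients are borrowed. Section 3 is Casson's construction [C], localized in the spirit of Quinn's controlled embedding theorem [Q1], [FQ, 5.4]. The stabilization in Theorem 3 follows Wall [W] and Kreck [K]. Lemma 4 is a form of an argument of Bing [B], and Lemma 5 adapts the amalgamation technique of [E]. The conclusion of Theorem 5 is modeled on Ancel's definition of a squeezable set.

## 2. Basic properties of negligible sets.

**Notation.** Manifolds are topological. We freely use general position, transversality and normal bundles in 4-manifolds, and handle decompositions of 5-manifolds [FQ, Chapters 8 and 9], [PRT]. In particular, homotopic flat links in a 4-manifold are ambient isotopic. A *ball* is the image of the closed unit ball under an open embedding of ℝ⁴. A *generalized 4-manifold* is a Euclidean neighborhood retract with the local homology of ℝ⁴.

Decompositions are upper semi-continuous, and π : M → M/𝒢 is the quotient map. A set is *saturated* if it is a union of elements of 𝒢. A homeomorphism is *supported in* S if it is the identity off S.

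We need four standard facts about a 4-manifold M.

1. If f : M → X is proper and cell-like and dim X < ∞, then X is a generalized 4-manifold, and f⁻¹(U) → U is a homotopy equivalence for every open U ⊂ X [L], [D].
2. A cell-like set G ⊂ M is *cellular* (it has arbitrarily small ball neighborhoods) if each neighborhood U of G contains a neighborhood V such that loops in V − G contract in U − G [F], [R].
3. If G is cellular and U is a neighborhood of G, then some uniform limit of homeomorphisms supported in U has G as a point inverse and is injective elsewhere [D].
4. (Bing's shrinking theorem [D].) Give M and M/𝒢 metrics ρ and σ inherited from their one-point compactifications. Suppose that for each ε > 0 there is a compactly supported homeomorphism h of M with σ(π∘h, π) < ε and diam h(G) < ε for all G ∈ 𝒢. Then M/𝒢 is a manifold.

**Lemma 1.** For a closed subset Y of a generalized 4-manifold X, the following are equivalent, and they imply dim Y ≤ 1.

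(a) Y is 1-LCC and dim Y ≤ 2.

(b) Every map of a disk into X can be approximated by maps into X − Y.

(c) The pair (U, U − Y) is 2-connected for every open U ⊂ X.

**Proof.** For orientable U, duality gives $H_i(U, U-Y) \cong H_c^{4-i}(U \cap Y)$. If (a) holds, then U − Y is therefore nonempty and connected for every small nonempty connected U. Triangulate the disk finely and move its vertices, edges and triangles off Y in turn. This proves (b).

Close maps into X are joined by small homotopies, so (b) implies (c).

If (c) holds, then Y is 1-LCC because X is locally contractible. Also $H_c^j(U \cap Y) = 0$ for j ≥ 2 and all orientable open U. Thus Y has cohomological dimension at most 1. Since Y is finite-dimensional, dim Y ≤ 1. ∎

**Definition.** Such a set Y is called *negligible*. Let 𝒢 be a cell-like decomposition of M, and let F be a closed saturated set containing all its non-singleton elements. We call (𝒢, F) a *negligible pair* if π(F) is 1-LCC in M/𝒢 and dim π(F) ≤ 1.

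Since π identifies M − F with M/𝒢 − π(F), the 1-LCC condition reads as follows.

(∗) Each neighborhood U of each element G ⊂ F contains a neighborhood V of G such that loops in V − F contract in U − F.

The definition involves only a neighborhood of F. Hence a negligible pair remains negligible when a neighborhood of F is embedded in another 4-manifold with F closed.

**Lemma 2.** Let (𝒢, F) be a negligible pair.

(a) The pair (U, U − F) is 2-connected for every saturated open U.

(b) Let K ⊂ F be closed and saturated, and let $\mathcal G_K$ consist of the elements of 𝒢 in K and the singletons outside K. Then $(\mathcal G_K, K)$ is a negligible pair.

(c) Every element of 𝒢 is cellular.

**Proof.** The quotient is finite-dimensional, so (a) follows from fact 1 and Lemma 1.

For (b), take 𝒢-saturated open neighborhoods V ⊂ U of an element G ⊂ K such that V contracts in U. By (a), a loop in V − K can be moved into V − F within the saturated open set V − K. By (a) again, it then contracts in U − F. This proves (∗) for K.

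Taking K = G and using fact 2 gives (c). ∎

**Definition.** A *π₁-null chain* is a sequence W₀ ⊂ W₁ ⊂ ⋯ ⊂ Wₙ of connected open subsets of a manifold in which each inclusion is trivial on π₁. A *nest* for 𝒢 is a sequence A₀ ⊂ A₁ ⊂ ⋯ ⊂ Aₙ of compact, connected, simply connected 4-dimensional submanifolds such that every element of 𝒢 that meets Aᵢ lies in int Aᵢ₊₁.

Let J be a saturated cellular set. Every neighborhood of J contains nests of balls of any length with J ⊂ int A₀. They are chosen from the outside in, using upper semi-continuity.

**Lemma 3.** Let (𝒢, F) be a negligible pair and let A₀ ⊂ ⋯ ⊂ Aₙ be a nest. For i ≥ 1, form the union of the elements lying in int Aᵢ, and let Uᵢ be its component containing Aᵢ₋₁. Then U₁ − F ⊂ ⋯ ⊂ Uₙ − F is a π₁-null chain.

**Proof.** Each Uᵢ is open, connected and saturated. The inclusion Uᵢ ⊂ Uᵢ₊₁ factors through the simply connected set Aᵢ. Apply Lemma 2(a). ∎

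## 3. Disks in π₁-null chains.

The manifolds in which we need embedded disks are not simply connected. In this section we show that a π₁-null chain of fixed length serves equally well, whatever the number of disks. We quote two results.

**The Geometric Casson Lemma** [C], [PRT]. Let S and S′ be transverse immersed surfaces in a 4-manifold. Suppose two points of S ∩ S′ have opposite signs and lie on a null-homotopic Whitney circle. Then regular homotopies of S and S′, fixed on the boundary, remove these two points and create no new points of S ∩ S′. (They may create self-intersections.)

**The Tower Theorem** [CP, Theorem A]. A Casson tower of height 4 contains a flat disk whose framed boundary is the attaching circle. (For height 6 this is due to Freedman [F].)

**Definition.** A framed curve in the boundary of a spin 4-manifold is *even* if the spin structure extends over a 2-handle attached along it. If the curve bounds a singular disk d, this means that the self-intersection number d·d, computed with the given framing, is even.

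**Remark (twisting).** Let N be the plumbed regular neighborhood of some immersed oriented surfaces in a spin 4-manifold, and let q be a double point. Choose a real function θ on the abstract surfaces that equals 2π near one preimage of q. Let θ vanish near all other preimages of double points and near the boundary. Rotating the normal disk over each x through the angle θ(x) defines a homeomorphism γ of N that fixes the surfaces.

Along a loop that changes sheets once at q, the derivative of γ is the essential loop in SO(4). Along a loop that avoids q, it is inessential. So γ changes the parity of a framed curve in the frontier of N that passes once through the plumbing at q. It preserves the parity of curves that avoid this plumbing.

Note also that the Clifford torus at q, pushed off N, has intersection number ±1 with any disk outside int N bounded by a curve of the first kind. It has intersection number 0 with any such disk bounded by a curve of the second kind. Clifford tori have zero intersection numbers with each other and with themselves.

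**Theorem 1.** Let W₀ ⊂ ⋯ ⊂ W₁₂ = W be a π₁-null chain in a spin 4-manifold with boundary. Let d₁, …, dₘ be singular disks in W₀ bounded by the components of a framed link in ∂W, all of which are even. Suppose t₁, …, tₘ ∈ H₂(W₀) satisfy tᵢ·tⱼ = 0 and tᵢ·dⱼ = δᵢⱼ for all i and j. Then the framed link bounds disjoint flat framed disks in W whose meridians contract in the complement of their union.

**Proof.** Since W₀ lifts to the universal cover of W₁, each tᵢ is represented by an immersed sphere in W₁. Adding copies of these spheres to the disks, we arrange that dᵢ·dⱼ = 0 for all i and j. For i = j this uses evenness.

All the surfaces lie in W₁, and loops in W₁ contract in W₂. Hence their equivariant intersection numbers in ℤ[π₁W₂] equal their integer intersection numbers.

Apply the Geometric Casson Lemma repeatedly in W₂, with S = d₁ and with S′ the union of all the other disks and all the spheres. Afterward d₁ meets t₁ once and misses all the other surfaces. The punctured sphere t₁ contracts the meridian of d₁, so π₁(W₂ − d₁) → π₁W₂ is an isomorphism. The surfaces dⱼ and tⱼ with j ≥ 2 therefore have the same equivariant intersection numbers in W₂ − d₁ as before.

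Repeat the argument there with d₂, and continue. We obtain disjoint immersed disks d₁, …, dₘ in W₂ whose meridians contract in W₂ − ⋃dᵢ.

Let N be a regular neighborhood of these disks in W₂. It is a union of kinky handles. Because dᵢ·dᵢ = 0, their attaching framings are the given ones. Let W′ₖ be the result of deleting the relative interior of N from Wₖ. For k ≥ 2 we have π₁W′ₖ ≅ π₁Wₖ, so these sets form a π₁-null chain.

Each double point has a standard framed curve in the frontier of N, along which the next stage of a Casson tower is to be attached. By twisting we make all these curves even. This is permissible because γ is an automorphism of the kinky handles that fixes their attaching regions. The curves bound singular disks in W′₃, and the Clifford tori supply classes dual to these disks.

Thus the hypotheses of the theorem hold again in the shorter chain W′₃ ⊂ ⋯ ⊂ W′₁₂. We carry out the construction four times, placing the successive stages in W₂, W₅, W₈ and W₁₁. The result is a disjoint family of Casson towers of height 4 whose complement has the same fundamental group as W.

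The Tower Theorem provides the flat disks. A meridian of such a disk can be moved to the boundary of the attaching region. It contracts in W, and hence in the complement of the towers. ∎

**Definition.** *Dual spheres* for disjoint 2-spheres a₁, …, aₘ are immersed spheres $a_1^*, \dots, a_m^*$ such that $a_i^*$ meets aᵢ transversely in one point and misses the other aⱼ.

**Theorem 2.** Let L₀ ⊂ ⋯ ⊂ L₁₄ = L be a π₁-null chain in a spin 4-manifold. Let a = {aᵢ} and b = {bᵢ} each be a family of m disjoint flat 2-spheres in L₀ with trivial normal bundles. Suppose that each family has dual spheres in L₀ and that aᵢ·bⱼ = δᵢⱼ. Then the manifolds obtained from L by surgery on a and by surgery on b are homeomorphic, by a homeomorphism that is the identity outside a compact set.

**Proof.** Make a transverse to b. Add parallel copies of the aⱼ to the spheres $a_i^*$ so that $a_i^* \cdot b_j = 0$ for all i and j. Pair the points of $a^* \cap b$ by immersed Whitney disks in L₁. Tube the interiors of these disks into copies of $b^*$ so that they miss b. Correct their framings by boundary twists about $a^*$.

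Push a off these disks by finger moves across the Whitney arcs that lie on b. This is an isotopy of a. Now perform the Whitney moves on $a^*$. The spheres $a^*$ are still dual to a, and they miss b. Tube $b^*$ into copies of $a^*$ so that $b^*$ misses a.

The meridians of a ∪ b now contract in L₁ − (a ∪ b). Let N be a regular neighborhood of a ∪ b. The sets Lₖ − int N, for k ≥ 1, form a π₁-null chain.

Pair the excess points of a ∩ b by disjoint Whitney circles, and push these to ∂N with their Whitney framings. Twisting preserves a and b, so it carries Whitney curves to Whitney curves. We may therefore assume that all the curves are even. They bound singular disks in L₂ − int N, and one Clifford torus from each pair of points gives dual classes.

Theorem 1 now provides disjoint flat framed Whitney disks. After the Whitney moves, aᵢ meets bᵢ once and misses the other bⱼ. A regular neighborhood of aᵢ ∪ bᵢ is then a punctured S² × S², and either surgery turns it into a 4-cell. The identity map of its boundary extends to a homeomorphism between these two cells. ∎

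## 4. Extension and engulfing.

**Theorem 3.** Let (𝒢, F) be a negligible pair on M, and let D₀ ⊂ ⋯ ⊂ D₁₆ be a nest of balls. Let N be an open set containing F ∪ (M − int D₀). Let e : N → M be an embedding that is the identity on M − int D₀. Suppose that on N ∩ int D₁₆ the map e preserves the orientation and, up to isomorphism, the spin structure of int D₁₆. Then there is a homeomorphism h of M, supported in D₁₆, with h | F = e | F.

**Proof.** The map e carries (𝒢, F) to a negligible pair (𝒢′, F′). It maps N ∩ int D₀ into int D₀ and fixes every element that misses D₀. So the Dᵢ form a nest for 𝒢′ as well, and the sets Uᵢ of Lemma 3 are the same for both decompositions. We get π₁-null chains

$$E_i = U_i - F, \qquad E_i' = U_i - F' \qquad (1 \le i \le 16).$$

It suffices to find a homeomorphism E₁₆ → E′₁₆ that agrees with e outside a compact subset of E₁₆. We can then extend it by e.

*A common stabilization.* The set M − N is a compact subset of E₁. Choose a compact 4-dimensional submanifold P ⊂ E₁ containing it in its interior. Then P′ = M − e(M − P) is a compact submanifold of E′₁ with boundary e(∂P). Enlarging P by 1-handles enlarges P′ by 1-handles, and conversely. So we may assume that both are connected.

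By hypothesis, the closed manifold $P \cup_e (-P')$ has a spin structure extending those of its two pieces. Both pieces lie in int D₁₆ ≅ ℝ⁴, so its signature is 0 by Novikov additivity. The topological spin bordism group in dimension 4 is detected by the signature [KT, Section 9]. Hence there is a spin cobordism from P to P′ that is a product on the boundary.

By surgery we make this cobordism connected and simply connected. Trading handles then leaves only handles of index 2 and 3. The middle level Q is a spin manifold, and it is obtained from each of P and P′ by surgery on circles.

Let Lᵢ = (Eᵢ − int P) ∪ Q. It is obtained from Eᵢ by surgery on circles, so the Lᵢ form a π₁-null chain. By means of e, it is also obtained from E′ᵢ by surgery on circles.

The circles in P contract in E₂, so they form an unlink in a ball of E₂. Since L₂ is spin, the surgeries replace this ball by a punctured connected sum Z of copies of S² × S². Let bᵢ and $b_i^*$ be the factor spheres in Z. Surgery on the bᵢ turns Z back into a ball, and so turns L₁₆ into E₁₆.

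In the same way we find Z′ ⊂ L₂, with factor spheres aᵢ and $a_i^*$, such that surgery on the aᵢ turns L₁₆ into E′₁₆.

*Matching the spheres.* We have orthogonal splittings

$$H_2(E_{16}) \oplus H_2(Z) \;=\; H_2(L_{16}) \;=\; H_2(E_{16}') \oplus H_2(Z').$$

The intersection forms of E₁₆ and E′₁₆ vanish, because both lie in ℝ⁴. So projection is an isometry of H₂(Z′) onto H₂(Z).

Every isometry of the form of a connected sum of copies of S² × S² is induced by a diffeomorphism [W], which may be assumed to fix a ball. After moving the spheres bᵢ and $b_i^*$ by such a diffeomorphism of Z, we have aᵢ·bⱼ = δᵢⱼ. Surgery on the bᵢ still turns Z into a ball.

Theorem 2, applied to L₂ ⊂ ⋯ ⊂ L₁₆, gives the required homeomorphism E₁₆ → E′₁₆. ∎

The next theorem is the main step. It pulls a piece of F into a small ball around the set where that piece is attached to the rest of F.

**Theorem 4.** Let (𝒢, F) be a negligible pair on M, and let F = F₁ ∪ F₂, where F₁ and F₂ are closed and saturated. Let B₀ ⊂ ⋯ ⊂ B₁₆ and D₀ ⊂ ⋯ ⊂ D₁₆ be nests of balls with

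$$F_1 \cap F_2 \subset \operatorname{int} B_0, \qquad F_1 \cup B_{16} \subset \operatorname{int} D_0 .$$

Then there is a homeomorphism of M, supported in D₁₆, that fixes F₂ − int B₁₆ pointwise and maps the rest of F into B₁₆. In particular, it maps F₁ into B₁₆.

**Proof.** We construct an embedding of a neighborhood of F with these properties and apply Theorem 3.

*Detaching F₁.* Choose disjoint open neighborhoods S₁ and S₂ of F₁ − int B₀ and F₂ − int B₀, with cl S₁ ⊂ int D₀. Then N₀ = int B₀ ∪ S₁ ∪ S₂ is a neighborhood of F.

Form Q from the disjoint union of N₀ and M − B₀ by identifying the two copies of S₂ − B₀. This set is both open and closed in N₀ − B₀, so Q is Hausdorff. Thus Q is a 4-manifold containing N₀. It immerses in M in the obvious way, and the part lying over int D₁₆ inherits a spin structure.

The sphere ∂B₁ in the summand M − B₀ divides Q into the outer part M − B₁ and an inner part Q₀ with boundary ∂B₁. The set F ∩ Q₀ = F₁ ∪ (F₂ ∩ B₁) is compact.

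*Closing up.* Choose a compact manifold neighborhood R of ∂B₁ ∪ (F ∩ Q₀) in Q₀. The closed spin 3-manifold ∂R − ∂B₁ bounds a compact spin 4-manifold. Attach this to R ∪ (M − B₁), and call the result M′. It contains a neighborhood of F, so (𝒢, F) is a negligible pair on M′.

For i ≥ 1, let B′ᵢ = M′ − (M − Bᵢ). This is a compact manifold with boundary ∂Bᵢ. Every element that meets B′ᵢ lies in int B′ᵢ₊₁.

In particular, there is a saturated open set between B′₁ and B′₂. Also B′₂ is the union of B′₁ and the simply connected shell B₂ − int B₁. By Lemma 2(a), every component of int B′₂ contains points outside F, and every loop in B′₂ is freely homotopic to one that misses F.

We now modify M′ inside int B′₂ − F. By connected sums and spin surgeries on circles, make B′₂ connected and simply connected. Its intersection form is even and unimodular. By connected sums with copies of ±E₈, make its signature 0. The form then has a hyperbolic basis x₁, y₁, …, xₘ, yₘ.

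*Removing the homology.* Now B′₂ ⊂ ⋯ ⊂ B′₁₅ is a nest. Lemma 3 gives a π₁-null chain U₃ − F ⊂ ⋯ ⊂ U₁₅ − F with B′₂ ⊂ U₃. The classes xᵢ and yᵢ are spherical. By Lemma 2(a) they are represented by immersed spheres in U₃ − F.

Delete a small open ball about an ordinary point of each xᵢ. The remainders of the xᵢ are disks with 0-framed unknotted boundaries and self-intersection number 0. The yᵢ are dual classes. Apply Theorem 1 and restore the balls. We obtain m disjoint flat framed spheres in int B′₁₆ − F whose meridians contract in their complement.

Surgery on these spheres turns B′₁₆ into a simply connected manifold with boundary S³ and Euler characteristic 1. This manifold is contractible, so it is a 4-cell by Freedman's theorem [F]. The spin structure extends across the surgeries. Let M″ be the manifold obtained from M′ in this way. There is a homeomorphism M″ → M that is the identity outside int B₁₆.

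*The embedding.* Some open neighborhood N₁ ⊂ N₀ of F is untouched by all these modifications. It therefore lies in M″, and we get an embedding e : N₁ → M. This embedding fixes the points of N₁ in S₂ − int B₁₆ and sends all other points into int B₁₆.

Extend e by the identity over N = N₁ ∪ (M − (B₁₆ ∪ cl S₁)). The extension is an embedding.

The part of M″ inside ∂D₁₆ is an open 4-cell, so it has only one spin structure. By construction, this structure restricts to the original one on N ∩ int D₁₆. Thus e satisfies the hypotheses of Theorem 3. ∎

## 5. Squeezing.

**Definition.** A homeomorphism k *η-squeezes* a set A relative to 𝒢 if diam k(A) < η and, for each G ∈ 𝒢, either k | G is the identity or diam k(G) < η. This is the condition in Ancel's definition of a squeezable set [A], except that 𝒢 need not be null.

**Lemma 4.** Let J be a straight segment in a chart of M, and suppose every element of 𝒢 that meets J is a singleton. For each η > 0, there is a homeomorphism, supported in any given neighborhood of J, that η-squeezes J.

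**Proof.** By uniform continuity we may measure distances in the chart, with J = [0,1] × {0}. Let C(r) be the closed r-neighborhood of J. Choose λ < min(1, η/6) with λ > 0, and choose n with (1 − λ)ⁿ < η. Choose r₀ so that C(r₀) lies in the given neighborhood and every element meeting it has diameter < λ.

We choose radii r₁ > r₂ > ⋯ > rₙ and homeomorphisms h₁, …, hₙ inductively. Write Hᵢ = h₁∘⋯∘hᵢ, with H₀ the identity. We require the following.

- Every element that meets C(rᵢ) lies in C(rᵢ₋₁).
- |Hᵢ₋₁(x) − Hᵢ₋₁(y)| ≤ |x − y| + λ for x, y ∈ C(rᵢ).
- The map hᵢ is supported in C(rᵢ), moves points by at most λ, and is multiplication by 1 − λ on J.

The second condition holds for small rᵢ, because Hᵢ₋₁ does not increase distances on J. For the third, push along lines parallel to J.

Then diam Hₙ(J) < η. An element G that misses C(r₁) is fixed. Otherwise, let j be the largest index such that G meets C(rⱼ), so that Hₙ(G) = Hⱼ(G). If j = 1, this set has diameter < 3λ. If j > 1, then hⱼ₋₁hⱼ(G) lies in C(rⱼ₋₁) and has diameter < 5λ. By the second condition, diam Hⱼ(G) < 6λ. ∎

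**Theorem 5.** Let (𝒢, F) be a negligible pair on M. Let F = F₁ ∪ F₂, where F₁ and F₂ are closed and saturated and F₁ ∩ F₂ is finite. Let D₀ ⊂ ⋯ ⊂ D₁₇ be a nest of balls with F₁ ⊂ D₀. Then for each η > 0, some homeomorphism supported in D₁₇ η-squeezes F₁ relative to 𝒢.

**Proof.** Elements are connected, so each point of Z = F₁ ∩ F₂ is a singleton element. It therefore has arbitrarily small connected saturated open neighborhoods U. For each of these, U − F is nonempty and connected. Hence each point of Z is the endpoint of a path that otherwise misses F.

Let U₁ be as in Lemma 3. Since U₁ − F is connected, there is a path in U₁ that passes once through each point of Z and otherwise misses F. By general position we replace it by an arc J ⊂ int D₁, with J ∩ F = Z, that is locally polyhedral in int D₁₇ ≅ ℝ⁴ except at Z.

An arc in ℝ⁴ that is locally polyhedral off a finite set is tame [CE], [Ca]. So J is a straight segment in some chart. It meets only singleton elements.

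By Lemma 4, some homeomorphism k′ supported in int D₁ η-squeezes J. Choose a nest of balls B₀ ⊂ ⋯ ⊂ B₁₇ ⊂ int D₁ with J ⊂ int B₀ and diam k′(B₁₇) < η. Apply Theorem 4 to the nests B₀ ⊂ ⋯ ⊂ B₁₆ and D₁ ⊂ ⋯ ⊂ D₁₇. Let h be the resulting homeomorphism, and put k = k′∘h.

Since h(F₁) ⊂ B₁₆, we have diam k(F₁) < η. Now let G be an element in F₂. If G misses B₁₆, then k | G = k′ | G, so G is fixed or has small image. If G meets B₁₆, then G and h(G) both lie in B₁₇, so diam k(G) < η. Elements outside F are singletons. ∎

It remains to divide F into pieces to which Theorem 5 applies. Here we use that π(F) has dimension at most 1.

**Lemma 5.** Let (𝒢, F) be a negligible pair with F compact. Write X = M/𝒢 and Y = π(F), and let δ > 0. There are compact sets Y₁, …, Yₘ of diameter < δ with union Y, a map s : M → M, and a negligible pair (𝒢′, s(F)) with the following properties.

(a) The map s is a uniform limit of compactly supported homeomorphisms, and σ(π∘s, π) < δ.

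(b) The elements of 𝒢′ are the sets s(G), for G ∈ 𝒢.

(c) The sets Pⱼ = s(π⁻¹(Yⱼ)) are 𝒢′-saturated, and any two of them have finite intersection.

**Proof.** Cover Y by relatively open sets V₁, …, Vₘ of diameter < δ whose frontiers in Y have dimension at most 0. Put Yⱼ = cl Vⱼ − (V₁ ∪ ⋯ ∪ Vⱼ₋₁), discarding empty sets. The union C of the frontiers is compact, has dimension at most 0, and contains every intersection Yᵢ ∩ Yⱼ with i ≠ j. Partition C into nonempty compact sets C₁, …, Cᵣ, each lying in a connected open set Oᵢ ⊂ X of diameter < δ.

We join the points of each Cᵢ by a tree. Take a sequence of successively finer finite partitions of Cᵢ into compact sets. Enclose each member in a connected open set, contained in the one chosen for its parent, with diameters tending to 0. In each of these open sets choose a vertex outside Y. Join it to the parent's vertex by an arc that lies in the parent's open set and misses Y. This is possible by Lemma 1(c).

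By general position, these arcs form disjoint, tame, locally finite trees in the manifold X − Y. The closure Tᵢ of the i-th tree is its end compactification, with end set Cᵢ. Thus Tᵢ ⊂ Oᵢ is contractible and Tᵢ ∩ Y = Cᵢ. By fact 1, π⁻¹(Tᵢ) is cell-like.

Let 𝒢⁺ be obtained from 𝒢 by making each π⁻¹(Tᵢ) a single element, and let F⁺ = F ∪ ⋃π⁻¹(Tᵢ). The image of F⁺ in M/𝒢⁺ is the union of a finite set and a copy of Y − C. So it has dimension at most 1.

To verify (∗), take 𝒢⁺-saturated open neighborhoods V ⊂ U of an element such that V contracts in U. A loop in V − F⁺ contracts in U − F by Lemma 2(a). By general position the contraction can be made to miss the trees. Hence (𝒢⁺, F⁺) is a negligible pair.

By Lemma 2(c), the sets π⁻¹(Tᵢ) are cellular. Use fact 3 to collapse them to points by a map s, supported in disjoint neighborhoods that lie in the sets π⁻¹(Oᵢ). Put 𝒢′ = s(𝒢⁺). Then M/𝒢′ ≅ M/𝒢⁺ and s(F⁺) = s(F), so (𝒢′, s(F)) is a negligible pair. Properties (a) and (b) hold by construction. The sets Pⱼ are saturated and meet only in the r collapsed points, which gives (c). ∎

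**Theorem 6.** If (𝒢, F) is a negligible pair on a 4-manifold M and F is compact, then 𝒢 satisfies Bing's shrinking criterion, and M/𝒢 is a manifold.

**Proof.** Let ε > 0. Since dim π(F) ≤ 1, we can cover π(F) by two finite families 𝒪₁ and 𝒪₂ of open sets of diameter < ε/3, each family being pairwise disjoint.

By Lemma 2(c) and compactness, there are finitely many nests of balls D₀ ⊂ ⋯ ⊂ D₁₈ whose innermost balls cover F, and each of which lies in π⁻¹(O) for some O ∈ 𝒪₁ ∪ 𝒪₂. Choose δ < ε/3 so that, for each of these nests and each i < 18, the distance from π(Dᵢ) to π(M − int Dᵢ₊₁) exceeds 2δ.

Apply Lemma 5 with this δ. For G ∈ 𝒢 the set π(s(G)) has diameter at most 2δ. So the chosen nests are also nests for 𝒢′. Each Yⱼ meets π(D₀) for one of the nests, and then Pⱼ ⊂ D₁. Assign that nest to Pⱼ. Number the pieces so that those whose nests lie over members of 𝒪₁ come first.

We choose homeomorphisms k₁, …, kₘ inductively, writing Hⱼ = k₁∘⋯∘kⱼ and H₀ = id. Choose ηⱼ so that Hⱼ₋₁ maps sets of diameter < ηⱼ to sets of diameter < ε/2. Apply Theorem 5 to 𝒢′, with F₁ = Pⱼ and with F₂ the union of the other pieces. It gives a homeomorphism kⱼ, supported in the outermost ball of the assigned nest, that ηⱼ-squeezes Pⱼ.

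For every G′ ∈ 𝒢′, either Hⱼ(G′) = Hⱼ₋₁(G′) or diam Hⱼ(G′) < ε/2. The second alternative holds when G′ ⊂ Pⱼ. By induction,

$$\operatorname{diam} H_m(s(G)) < \varepsilon/2 \quad \text{for every } G \in \mathcal G .$$

Now Hₘ is a composite of two homeomorphisms, one for each family 𝒪ᵢ. Each preserves the disjoint sets π⁻¹(O), for O in its family, and is the identity elsewhere. Hence

$$\sigma(\pi \circ H_m \circ s,\ \pi) < 2\varepsilon/3 + \delta < \varepsilon .$$

Replace s by a sufficiently close homeomorphism. The resulting composite satisfies the conditions of fact 4. ∎

## 6. Consequences.

We use two theorems of Quinn. First, a proper cell-like map between 4-manifolds can be approximated by homeomorphisms to within any open cover of the target [Q1]. Second, a connected generalized 4-manifold that has a manifold point is the image of a 4-manifold under a proper cell-like map [Q1], [Q2].

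**Proof of the Main Theorem.** The space X is finite-dimensional, so it is a generalized 4-manifold. By Lemma 1, dim Y ≤ 1.

Replace f over X − Y by a homeomorphism, with error tending to 0 near Y and at infinity. This gives a proper cell-like map f′ that is injective over X − Y. Its point inverses, together with F = f⁻¹(Y), form a negligible pair (𝒢, F).

Let y ∈ Y, and let K be the preimage of a compact neighborhood of y in Y. By Lemma 2(b) and Theorem 6, $M/\mathcal G_K$ is a manifold. The induced map $M/\mathcal G_K \to X$ is a homeomorphism over a neighborhood of y. Thus X is a manifold, and f is a near homeomorphism by Quinn's first theorem. ∎

**Corollary 1.** A generalized 4-manifold X is a manifold if and only if every map of a disk into X can be approximated by maps that miss the singular set of X.

**Proof.** Only sufficiency needs proof. The singular set is negligible, so every component of X has manifold points. By Quinn's second theorem, X is a proper cell-like image of a 4-manifold. Apply Lemma 1 and the Main Theorem. ∎

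The next statement is the form in which the 1-LCC shrinking theorem is used in high dimensions. It does not require X to have any manifold points.

**Corollary 2.** Let f : M → X be a proper cell-like map from a 4-manifold onto a finite-dimensional metric space, and let Y ⊂ X be negligible. Then f can be approximated by proper cell-like maps that are injective over Y.

**Proof.** Factor f as M → X′ → X, where the first map collapses only the point inverses over Y. By fact 1, the set f⁻¹(Y) satisfies (∗). So the first map is a near homeomorphism by the Main Theorem. The second map is cell-like and injective over Y. ∎

The method also removes the ANR hypothesis from the taming theorem of [BDVW].

**Corollary 3.** Let Y be a compact 1-LCC subset of a 4-manifold M with dim Y ≤ 1. Let K ⊂ M be closed with dim K ≤ 2, and let ε > 0. Then some homeomorphism of M that moves points less than ε carries Y off K. In particular, Y has embedding dimension at most 1.

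**Proof.** Follow the proof of Theorem 6 with 𝒢 trivial and F = Y. Let Z be the finite set in which the pieces Pⱼ meet. After composing s with a small homeomorphism, we may assume that Z misses K.

Suppose inductively that Z ∪ P₁ ∪ ⋯ ∪ Pⱼ₋₁ misses K′ = Hⱼ₋₁⁻¹(K). The set K′ separates no connected open subset of M. So, in the proof of Theorem 5 for Pⱼ, the arc J and then the ball B₁₆ can be chosen to miss K′.

Take kⱼ to be the homeomorphism given by Theorem 4. It sends Pⱼ into B₁₆, and it sends every other point of s(Y) to itself or into B₁₆. So the induction continues, and Hₘ(s(Y)) misses K. The size estimate is the same as before. Finally, replace s by a nearby homeomorphism. ∎

**Remark.** The dimension bound in the Main Theorem is sharp. Let X be the open cone on the Poincaré homology sphere. It is a cell-like image of a 4-manifold, but it is not a manifold at the vertex. The cone on the 2-skeleton of a triangulation is a closed 3-dimensional 1-LCC set containing the vertex.

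It is also essential that the hypothesis concerns a closed set. Daverman and Walsh [DW] constructed a non-shrinkable decomposition of S⁴ into points and a null sequence of cellular arcs. The images of these arcs form a countable set of negligible points with 0-dimensional closure.

The Main Theorem does not contain the results of [MOR] and [A], which allow the non-singleton elements to be dense. Nor does it give a full 4-dimensional substitute for the disjoint disks property: it says nothing when disks cannot be pushed off the singular set.
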